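\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\CalL}{\mathcal L}
\newcommand{\CalU}{\mathcal U}
\newcommand{\CalO}{\mathcal O}
\newcommand{\CalB}{\mathcal B}
\newcommand{\CalK}{\mathcal K}
\newcommand{\CalF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title{Pantograph opers,\\ and the quantum cohomology of\\ instanton moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an ODE/IM correspondence for the quantum intermediate long wave hierarchy of every rank $r$, that is, for quantum multiplication on the moduli spaces of $U(r)$ instantons. For generic twist $\tau$, the eigenstates are in bijection with the monodromy-free equations $L\psi(z)=\lambda (z/\tau)^g\psi(z/\tau)$, where $L$ is a differential operator of order $r$. The eigenvalues of the Baxter operators are the connection coefficients of these equations. The link is a finite form of the noncommutative Jacobi identity, which also yields generators and relations for the quantum cohomology ring.
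\end{abstract}

\tableofcontents

\section{Introduction}

Instanton moduli spaces tie four dimensional gauge theory to the integrable structure of two dimensional conformal field theory. The equivariant cohomology of the moduli spaces of $U(r)$ instantons is the Fock space of $r$ bosons. Quantum multiplication by the divisor class \cite{OP,MO} is the Hamiltonian of the quantum intermediate long wave (ILW) hierarchy \cite{Lit}, and the quantum parameter $\tau$ is its twist. At $\tau=1$ the hierarchy degenerates to quantum KdV. That case is the subject of the ODE/IM correspondence, which attaches to every eigenstate a differential operator with apparent singularities \cite{DT,BLZ,FF}; see \cite{CM,MR} for rigorous results. For $\tau\neq1$ the spectrum has been described by Bethe equations \cite{Lit,FJM,AO,LV}, but we know of no corresponding spectral problem.

Grekov and Nekrasov \cite{GN} showed that a generating function of the $q$-characters of a circular quiver is an ordered product of first order difference operators. In \cite{GN2} they suggested that equations for such $q$-characters should help to solve quantum ILW. In this paper we find the spectral problem of quantum ILW along these lines. It is a differential equation with a rescaled argument, also called a pantograph equation:
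\beq
L\psi(z)=\lambda\,(z/\tau)^g\,\psi(z/\tau),\qquad L=\prod_{\alpha=1}^r(-z\partial_z-a_\alpha)-z+\dots
\label{eq:panto}
\eeq
The omitted terms are rational in $z$, and their poles must create no monodromy. We prove that, for every rank, every level and generic $\tau$, these equations are in bijection with the eigenstates, and that their connection coefficients are the eigenvalues of the Baxter operators.

Several ingredients have predecessors. The Bethe equations and the energy formula are known, and we rederive them because we need the eigenvectors. Functionals vanishing on twisted commutators were used for the Bethe ansatz in \cite{FJMM}, and eigenvalues of toroidal transfer matrices were expressed by $q$-characters in \cite{FJMM2}. Our Baxter operators are built from the Cauchy kernel, as in \cite{KMS}, and extend the vacuum sums of \cite{FLS}. The passage between Bethe roots and $L$ adapts the bispectral transforms of \cite{W,MTV}. Removing spurious Bethe solutions by polynomiality goes back to \cite{MV}. Dual Bethe equations for ILW are discussed in \cite{FJM}, and $q$-difference opers for toroidal algebras were proposed in \cite{KZ,FJM2}.

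Here is the plan. Section {\bf 2} proves the finite Jacobi identity, identifies the equations \eqref{eq:panto} with polynomials whose $q$-characters have no poles, and counts them. Section {\bf 3} applies this to the ILW hierarchy and contains the main result, Theorem 3. Section {\bf 4} gives the meaning in gauge theory, examples, and the limits of the result.

\section{Noncommutative identities and opers}

Throughout, $r\geq1$, the number $g>0$ is irrational, and $a_1,\dots,a_r\in\BC$ are distinct modulo $\Lambda=\BZ+g\BZ$. The twist satisfies $0<|\tau|<1$, and a value of $\log\tau$ is fixed. We put
\[
P(y)=\prod_{\alpha=1}^r(y-a_\alpha),\qquad \ve_1=-1,\quad \ve_2=g,\quad \ve_3=1-g .
\]
Let $D_N$ be the number of $r$-tuples of partitions of total size $N$.

\subsection{Finite Jacobi identity}

For a monic polynomial $Q$ of degree $N$ define
\[
\fa(y)=\tau\,\frac{P(y-\ve_3)}{P(y)}\prod_{c=1}^3\frac{Q(y+\ve_c)}{Q(y-\ve_c)} .
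\]
For $\{c,c'\}=\{1,2\}$ and $j,k\geq0$ define the \emph{truncated $q$-characters}
\begin{multline}
\chi^{(c)}_{j,k}(y)=\frac{Q(y-\ve_{c'})\,Q(y-k\ve_c)\,Q(y-j\ve_3)}{Q(y)}\prod_{i=0}^{k-1}P(y-i\ve_c)\\
\times\sum_{\mu}\prod_{(s,t)\in\mu}\fa(y-s\ve_c-t\ve_3),
\label{eq:chi}
\end{multline}
where $\mu$ runs over the Young diagrams in the rectangle $0\leq s<k$, $0\leq t<j$. We call $Q$ \emph{regular} if all $\chi^{(2)}_{j,k}$ are polynomials.

Let $T$ be the shift $y\mapsto y+1$. Put
\[
A(y)=\frac{P(y)Q(y-g)}{Q(y)},\quad B(y)=\frac{Q(y+1-g)}{Q(y)},\quad q(y)=Q(y-g)Q(y+1-g),
\]
\[
M=A-TB,\qquad S=\tau^yT^g,\qquad \CalL=S^{-1}M .
\]
The next lemma is a finite version of the identity of \cite{GN}.

\medskip
{\bf Lemma 1.} \emph{Up to nowhere vanishing exponential factors:}
\begin{enumerate}
\item \emph{the coefficient of $T^{j\ve_3-kg}$ in $q\CalL^{j+k}$ is $\chi^{(2)}_{j,k}(y+j\ve_3-g)$;}
\item \emph{the coefficient of $T^{-k-(j+1)\ve_3}$ in $q\CalL^{-j-1}$, expanded in $T^{-1}$, is $\chi^{(1)}_{j,k}(y-k)$.}
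\end{enumerate}

{\bf Proof.} We have
\[
(\CalL f)(y)=\tau^{g-y}\big(A(y-g)f(y-g)-B(y+\ve_3)f(y+\ve_3)\big).
\]
So the first coefficient is a sum over paths with $j$ steps $\ve_3$ and $k$ steps $-g$. For the path that makes all steps $\ve_3$ first, the weight times $q$ telescopes to the first line of \eqref{eq:chi}. Exchange a step $\ve_3$ with a following step $-g$ that ends at $\xi$. This multiplies the weight by
\[
\tau\,\frac{A(\xi-\ve_3)B(\xi)}{A(\xi)B(\xi+g)}=\fa(\xi).
\]
The exchanges leading to a given path are the boxes of $\mu$, which proves (1).

For (2) use $\CalL^{-1}=-\sum_{m\geq0}(B^{-1}T^{-1}A)^mB^{-1}T^{-1}S$. The paths now have $k$ steps $-1$ and $j+1$ steps $-\ve_3$, and the last step is $-\ve_3$. The path that makes all steps $-1$ first gives the first line of \eqref{eq:chi}. Exchanging a step $-1$ that ends at $\xi$ with a following step $-\ve_3$ again multiplies the weight by $\fa(\xi)$. $\blacksquare$

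\subsection{Pantograph opers}

The Mellin transform identifies $y$ with $\vt=-z\partial_z$, the shift $T$ with $z$, and $S$ with the operator
\[
(S\psi)(z)=(z/\tau)^g\psi(z/\tau).
\]
A \emph{pantograph oper of level $N$} is a monic operator $L$ of order $r$ in $\vt$, with coefficients rational in $z$, such that:
\begin{enumerate}
\item[(O1)] the coefficients of $L-P(\vt)+z$ vanish at $z=0$ and are bounded at $z=\infty$;
\item[(O2)] for every $n$, all solutions of the differential equation $(S^{-1}L)^n\psi=0$ are meromorphic on the universal cover of $\BC^\times$;
\item[(O3)] the coefficient of $\vt^{r-1}$ in $L-P(\vt)+z$ is $z\partial_z\log\big(W(z/\tau)/W(z)\big)$, where $W$ is a monic polynomial of degree $N$ with $W(0)\neq0$.
\end{enumerate}
Condition (O2) says that all solutions of \eqref{eq:panto} in power series of $\lambda$ have meromorphic coefficients. The roots of $W$ may be multiple. For a differential operator $K$ we write $K'=SKS^{-1}$; it is obtained by the substitution $z\to z/\tau$, $\vt\to\vt+g$.

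\medskip
{\bf Theorem 1.} \emph{For every $\tau$ there is a bijection between regular polynomials $Q$ of degree $N$ and pantograph opers $L$ of level $N$. Corresponding $Q$ and $L$ satisfy
\beq
LK=K'M ,
\label{eq:dress}
\eeq
where $K$ is a monic operator of order $N$ in $\vt$, rational in $z$, whose values at $z=0$ and $z=\infty$ are $Q(\vt-g)$ and $Q(\vt+1-g)$. If $Q$ is regular, then all $\chi^{(1)}_{j,k}$ are polynomials too.}

\medskip
{\bf Proof.} \emph{Step 1: from $Q$ to $L$.} For a meromorphic function $\phi$ with finitely many poles put $\hat\phi(z)=\sum\operatorname{Res}\phi(y)z^{-y}dy$. This map intertwines the two actions of $y,T,S$, and its kernel consists of the entire functions.

Let $Q$ be regular, and let $\CalU$ be the span of all $\CalL^nf$ with $f$ entire and $n\geq0$. By Lemma 1, $q\,\CalU$ consists of entire functions. So $\hat\CalU$ is a finite dimensional space of finite sums of terms $z^{-\eta}(\log z)^k$. It is invariant under monodromy, because $\CalL$ commutes with $e^{2\pi iy}$ up to a constant. Hence $\hat\CalU$ is the kernel of an operator
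\[
K=\vt^m+k_1(z)\vt^{m-1}+\dots
\]
with rational coefficients, finite at $0$ and $\infty$. Its Wronskian is a power of $z$ times a monic polynomial $W$ with $W(0)\neq0$, and $k_1=\text{const}+z\partial_z\log W$.

Let $c(z)$ clear the denominators of $K'$. Since $M\CalU\subset S\CalU$, the difference operator $cK'M$ maps $\CalU$ to entire functions. As $\CalU$ contains all entire functions, the rational coefficients of $cK'M$ are polynomials in $y$. So $cK'M$ is a differential operator in $z$ which annihilates $\hat\CalU$. It is therefore right divisible by $K$. This gives \eqref{eq:dress} with $L$ monic of order $r$.

\emph{Step 2: conditions (O1) and (O3).} Regard \eqref{eq:dress} as an identity of series in $\vt^{-1}$. Let $K_0(y)$, $K_\infty(y)$ be the values of $K$ at $z=0,\infty$. The value of $z^{-1}L$ at $z=\infty$ is
\[
-K_\infty(y+g-1)B(y)/K_\infty(y).
\]
It is a polynomial and tends to $-1$ as $y\to\infty$, so it equals $-1$. Then $K_\infty(y)/Q(y+1-g)$ is a periodic rational function. Hence $K_\infty(y)=Q(y+1-g)$ and $m=N$.

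The value of $L$ at $z=0$ is the polynomial
\[
L_0(y)=P(y)\,R(y+g)/R(y),\qquad R(y)=K_0(y)/Q(y-g).
\]
The roots of $K_0$ and $K_\infty$ agree modulo $\BZ$, since both give the eigenvalues of the monodromy on $\hat\CalU$. So $R$ has as many zeros as poles in each class modulo $\Lambda$. Consequently, in each class, $L_0$ and $P$ have the same number of roots and the same sum of roots. A class contains at most one root of $P$, so $L_0=P$ and $R=1$. This proves (O1).

Now $\deg W=k_1(\infty)-k_1(0)=N$. The subleading terms of \eqref{eq:dress} give (O3).

\emph{Step 3: condition (O2).} Let $\CalO_z$ be the holomorphic germs at $z\neq0$. We have $LKQ(\vt)=K'\mathcal M$, where
\[
\mathcal M=P(\vt)Q(\vt-g)-zQ(\vt+1-g)
\]
has order $N+r$ and no singular points in $\BC^\times$. The map $KQ(\vt):\CalO_z\to K\CalO_z$ is onto, with kernel of dimension $2N$. The map $K'\mathcal M:\CalO_z\to K'\CalO_z$ is onto, with kernel of dimension $2N+r$. Therefore
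\beq
S^{-1}L:K\CalO_z\longrightarrow K\CalO_{z/\tau}
\label{eq:onto}
\eeq
is onto, with kernel of dimension $r$. So $(S^{-1}L)^n$ has $rn$ independent solutions in $K\CalO_z$, and these are meromorphic.

\emph{Step 4: the second family.} By (O1), $L$ is invertible in the ring $\BC[\vt]((z^{-1}))$. Since $q(\vt)$ annihilates $\hat\CalU$, we have $q(\vt)=ZK$ for a differential operator $Z$ with rational coefficients. Then $q\CalL^{-n}=Z(L^{-1}S)^nK$ has entire coefficients. By Lemma 1, all $\chi^{(1)}_{j,k}$ are polynomials.

\emph{Step 5: from $L$ to $Q$.} Let $L$ be a pantograph oper. For $z\in\BC^\times$, with local coordinate $t$, define $U_z\subset\BC((t))$ recursively. Put $U_z=\BC[[t]]$ if $|z|$ exceeds the moduli of all singular points, and in general
\[
U_z=\{\psi:\ L\psi\in SU_{z/\tau}\}.
\]
Say that $U\subset\BC((t))$ has \emph{weight} $e$ if, for large $k$, it contains $t^k\BC[[t]]$ with codimension $k$, and the $k$ orders of vanishing less than $k$ that occur in $U$ add up to $\binom k2-e$.

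We claim that the solutions in (O2) are dense in $U_z$, and that $U_z$ has weight $\ord_zW$. Both statements hold for large $|z|$. Assume them at $z/\tau$. By (O2), $L$ has at most a regular singularity at $z$, with $r$ distinct integer exponents. So it maps $t^{k+r}\BC[[t]]$ bijectively onto $t^k\BC[[t]]$ for large $k$. By (O2) again, $L$ maps $U_z$ onto $SU_{z/\tau}$, and density follows. The orders occurring in $U_z$ are the $r$ exponents, together with the orders in $U_{z/\tau}$ increased by $r$. By (O3) the exponents add up to $\binom r2+\ord_{z/\tau}W-\ord_zW$. This proves the claim.

At a root of $W$ of multiplicity $e$, the space $WU_z$ is thus cut out in $\BC[[t]]$ by $e$ linear conditions. Their differential orders can be taken distinct, and then add up to $\binom e2+e$. Let $c_1,\dots,c_N$ be all these conditions, and consider the matrix $c_i(z^{j-y})$, $0\leq j\leq N$. An entry is an exponential times a polynomial in $j-y$. Expand these polynomials in powers of $j$ and apply the Cauchy--Binet formula. Every maximal minor is a common exponential times a polynomial in $y$ of degree at most $N$. For the columns $j<N$ the degree is exactly $N$, since the leading coefficient is a nonzero multiple of a product of ordinary and confluent Vandermonde determinants. Make this polynomial monic and call it $Q(y+1-g)$.

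Cramer's rule now gives a function $\Psi(z,y)=Kz^{-y}$ lying in every $U_z$. Here $K$ has order $N$, the product $z^yW\Psi$ is a polynomial in $z$ of degree $N$, and
\[
\Psi\sim Q(y-g)z^{-y}\quad(z\to0),\qquad \Psi\sim Q(y+1-g)z^{-y}\quad(z\to\infty).
\]
For generic $y$, any element of $z^{-y}\BC(z)$ lying in all $U_z$ is a finite combination of the $\Psi(z,y-i)$, $i\in\BZ$. Apply this to $S^{-1}L\Psi$, with $y+g$ in place of $y$. By (O1) only $\Psi(z,y+g)$ and $\Psi(z,y+g-1)$ occur. Their coefficients are read off at $z=0$ and $z=\infty$, and the result is \eqref{eq:dress}. The leading coefficient of $K$ is then invariant under $z\to z/\tau$, so $K$ is monic.

It remains to show that $Q$ is regular. Write $\CalL^n=\sum_j\kappa_j(y)T^{j-ng}$. By \eqref{eq:dress},
\[
(S^{-1}L)^n\Psi(z,y)=\sum_j\kappa_j(y_j)\Psi(z,y_j),\qquad y_j=y+ng-j .
\]
Fix $j$ and multiply by $z^{y_j}W$. The left side becomes a Laurent polynomial in $z$ whose coefficients are entire in $y$. The part of the right side with indices $\geq j$ is a polynomial in $z$, and it has the same coefficients as the left side in degrees $\geq N$. Its remaining $N$ coefficients are determined by the conditions $c_i$, with determinant $Q(y_j+1-g)$ up to an exponential. Its constant term is $W(0)Q(y_j-g)\kappa_j(y_j)$. Hence $q\kappa_j$ is entire, and $Q$ is regular by Lemma 1.

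\emph{Step 6: the maps are inverse.} Start from $L$. The identity $K\CalL^n=(S^{-1}L)^nK$ shows that the operator $K$ of Step 5 annihilates $\hat\CalU$, which has dimension $N$ by Step 2. So it is the operator of Step 1, and we recover $L$.

Start from $Q$. By \eqref{eq:onto} and induction, $K\CalO_z\subset U_z$. So $Kz^{-y}$ is proportional to $\Psi$. The ratio of the leading terms at $0$ and $\infty$ is $Q(y-g)/Q(y+1-g)$, and it determines $Q$. $\blacksquare$

\subsection{Counting the opers}

Call $Q=\prod_i(y-\xi_i)$ a \emph{Bethe polynomial} if $\xi_i-\xi_j\notin\{0,\pm\ve_1,\pm\ve_2,\pm\ve_3\}$ for $i\neq j$, and for all $i$
\beq
P(\xi_i)P(\xi_i-\ve_3)\neq0,\qquad \fa(\xi_i)=-1 .
\label{eq:bethe}
\eeq
Let $\mathcal X_\tau$ be the scheme of monic $Q$ of degree $N$ for which all $\chi^{(1)}_{j,k}$ and $\chi^{(2)}_{j,k}$ are polynomials. Its equations say that the numerators are divisible by the monic denominators. They are polynomial in $\tau$ and make sense at $\tau=0$. By Theorem 1, for $\tau\neq0$ its points are the regular polynomials.

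\medskip
{\bf Theorem 2.} \emph{For all but finitely many $\tau$, the scheme $\mathcal X_\tau$ consists of $D_N$ reduced points, and these are the Bethe polynomials of degree $N$. In particular there are exactly $D_N$ pantograph opers of level $N$.}

\medskip
{\bf Proof.} \emph{Bethe polynomials are regular.} Consider the functions $f$ with at most simple poles at the points $\xi+g$ and $\xi+g-1$, for each root $\xi$, whose residues there are proportional to the pair
\[
\big(P(\xi)Q(\xi-g),\ -\tau Q(\xi+1-g)\big).
\]
Then $Mf$ has at most simple poles at $\xi$, $\xi-1$ and $\xi+g-1$. The residue at the last point vanishes by \eqref{eq:bethe}. The first two residues are $f(\xi)/Q'(\xi)$ times $P(\xi)Q(\xi-g)$ and $-Q(\xi+1-g)$, where $Q'$ is the derivative. So $\CalL f$ is a function of the same kind. Hence $q\CalL^n$ preserves entire functions, and Lemma 1 applies.

\emph{Lower bound.} Take $r$ Young diagrams of total size $N$. To the box $(i,j)$ of the diagram $\alpha$, with $i,j\geq0$, attach the root
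\beq
\xi=a_\alpha+i\ve_1+j\ve_2+c_{ij}\tau^{n_{ij}} .
\label{eq:roots}
\eeq
Here $n_{ij}$ is the number of boxes $(i',j')$ of that diagram with $i'\geq i$ and $j'\geq j$. Put $n_{ij}=0$, $c_{ij}=1$ outside the diagram. For each box,
\[
n_{ij}+n_{i+1,j+1}=1+n_{i+1,j}+n_{i,j+1}.
\]
Collecting the small factors in $\fa(\xi)=-1$, we find that the powers of $\tau$ cancel, and the equation becomes
\[
c_{ij}\,c_{i+1,j+1}=u_{ij}\,c_{i+1,j}\,c_{i,j+1}.
\]
The function $u_{ij}$ is holomorphic near $\tau=0$, where it is a nonzero constant. At $\tau=0$ this system is triangular. The implicit function theorem gives a solution with all $c_{ij}\neq0$. We obtain $D_N$ distinct Bethe polynomials for small $\tau\neq0$.

\emph{Upper bound.} At $\tau=0$ only $\mu=\emptyset$ survives in \eqref{eq:chi}. For large $j,k$ the factors $Q(y-k\ve_c)$ and $Q(y-j\ve_3)$ are coprime to $Q(y)$. So near any point of $\mathcal X_0$, for large $k$,
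\beq
Q(y)\ \Big|\ Q(y-\ve_{c'})\prod_{i=0}^{k-1}P(y-i\ve_c),\qquad \{c,c'\}=\{1,2\}.
\label{eq:classical}
\eeq
Thus the multiplicity of a root $y$ is at most that of $y-\ve_{c'}$, plus one if $y\in a_\alpha+\BZ_{\geq0}\,\ve_c$ for some $\alpha$. It follows that the roots are simple, have the form $a_\alpha+i\ve_1+j\ve_2$, and fill $r$ Young diagrams. For a first order deformation $\delta_{ij}$ of the roots, \eqref{eq:classical} with $c=2$ gives $\delta_{0j}=0$ and $\delta_{ij}=\delta_{i-1,j}$. So $\mathcal X_0$ consists of at most $D_N$ reduced points.

No root escapes to infinity as $\tau\to0$. Otherwise, translate $y$ so that such a root stays at $0$, rescale $P$ and $Q$, and pass to a subsequence. Then $P\to1$, and $Q$ tends to a nonzero polynomial $Q_*$ with $Q_*(0)=0$. By the maximum principle the limits of the $\chi^{(2)}_{j,k}$ have no poles. This gives $Q_*(y)\mid Q_*(y+1)$, which is impossible.

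Hence $\mathcal X_\tau$ has length at most $D_N$ for small $\tau$, and consists of the points \eqref{eq:roots}. The family is algebraic in $\tau$, so the same conclusion holds outside a finite set, with the analytic continuations of these points. $\blacksquare$

\section{Application to the quantum ILW hierarchy}

\subsection{A short review of Jack polynomials}

Let ${\sf P}_\mu(u_1,\dots,u_m)$, with $\mu_1\geq\dots\geq\mu_m$ in $\BZ$, be the monic Jack Laurent polynomials with parameter $1/g$. Put
\[
\Delta(u)=\prod_{i<j}(u_i-u_j),\qquad y_i=\mu_i+g(m-i),\qquad |y\rangle=\Delta^g\,{\sf P}_\mu/{\sf P}_\mu(1^m).
\]
We use the following facts from \cite[Ch.~VI]{Mac}. The number ${\sf P}_\mu(1^m)$ is a constant times $\prod_{i<j}\Gamma(y_i-y_j+g)/\Gamma(y_i-y_j)$. The operator
\[
{\sf H}(u)=\sum_i(u_i\partial_{u_i})^2-2g(g-1)\sum_{i<j}\frac{u_iu_j}{(u_i-u_j)^2}
\]
acts on $|y\rangle$ by $E=\sum y_i^2$. The elementary symmetric functions act by
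\beq
e_k|y\rangle=\sum_{|I|=k}\pi_I(y)\,|y+1_I\rangle,\qquad \pi_I(y)=\prod_{i\in I,\,j\notin I}\frac{y_i-y_j+g}{y_i-y_j}.
\label{eq:pieri}
\eeq
For generic $y\in\BC^m$ this defines commuting difference operators, and $e_m$ is invertible. Let $p_k$, $k\neq0$, be the corresponding power sums. They involve only nonnegative shifts for $k>0$, and only nonpositive shifts for $k<0$. We also need the diagonal operators
\[
\deg=\sum_iy_i,\qquad d_a=\prod_i\gamma(y_i-a),\qquad \gamma(y)=\frac{\Gamma(y+g)}{\Gamma(y+1)}.
\]

By orthogonality on the torus, an operator $X$ on the span of the Jack functions has a formal kernel $X(u,v)$. Left and right multiplication by $p_k$ multiply the kernel by $p_k(u)$ and $p_k(v)$. Left and right multiplication by $E$ apply ${\sf H}(u)$ and ${\sf H}(v)$. By the Cauchy identity and the norm formula, the kernel of $d_0$ is a constant times
\[
\CalK_m(u,v)=\Delta(u)^g\Delta(1/v)^g\prod_{i,j}(1-u_i/v_j)^{-g}.
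\]
In particular
\beq
\big({\sf H}(u)-{\sf H}(v)\big)\CalK_m=0 .
\label{eq:kernel}
\eeq
After division by $\CalK_m$ this is a rational identity, so it holds on every branch. Likewise, an identity of difference operators with rational coefficients holds for generic $y$ once it holds on a Zariski dense set of partitions.

\subsection{The integrals of motion}

Let $V=\BC[t^\beta_k]$, where $1\leq\beta\leq r$, $k\geq1$ and $t^\beta_k$ has degree $k$. Its component $V_N$ of degree $N$ has dimension $D_N$. With $\partial^\beta_k=\partial/\partial t^\beta_k$, the ILW Hamiltonian is
\begin{multline}
{\bf H}=\sum_\beta\Big(\sum_{k,l}\big(kl\,t^\beta_{k+l}\partial^\beta_k\partial^\beta_l+g(k+l)\,t^\beta_kt^\beta_l\partial^\beta_{k+l}\big)+2a_\beta\sum_kk\,t^\beta_k\partial^\beta_k\Big)\\
+(1-g)\sum_k k^2\sum_{\alpha,\beta}\Big(\operatorname{sgn}(\alpha-\beta)-\frac{1+\tau^k}{1-\tau^k}\Big)t^\alpha_k\partial^\beta_k .
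\label{eq:ILW}
\end{multline}
Let $\CalF^\alpha_n$ be spanned by the vectors $|y\rangle$ with $y_i=a_\alpha+\mu_i+g(n-i)$, where $\mu_1\geq\dots\geq\mu_n$ are integers. It is preserved by all $p_k$. Define
\[
{\bf R}_\beta=\exp\Big(-g\sum_{k\geq1}\frac{t^\beta_k}{k}\ad p_{-k}\Big)\exp\Big(\sum_{k\geq1}\partial^\beta_k\,\ad p_k\Big)(d_{a_\beta}),
\]
\[
{\bf A}^\alpha_n=\Tr_{\CalF^\alpha_n}\big(\tau^{\deg}\,{\bf R}_1\cdots{\bf R}_r\big),\qquad {\bf A}^\alpha(\lambda)=\sum_{n\geq0}\lambda^n{\bf A}^\alpha_n .
\]
These are the \emph{Baxter operators}. They preserve $V_N$, since only terms of degree zero contribute to the trace. The trace converges: $d_{a_\alpha}$ vanishes for $\mu_n<0$, and the matrix elements grow at most polynomially in $\mu$. In terms of kernels, ${\bf R}_\beta$ is a Cauchy kernel times a normally ordered product of $2n$ vertex operators. Thus ${\bf A}^\alpha_n$ is a nonlocal integral of motion of Coulomb gas type, cf.\ \cite{FLS,FJM}.

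Now let $0<\tau<1$, and let $L$ be a pantograph oper. By (O1), the equation $L\psi=0$ has a basis of solutions behaving as a power of $z$ times $\exp(-r\omega z^{1/r})$, $\omega^r=1$, for $z\to+\infty$. Let $\psi_0$ be the solution with $\omega=1$, which decays fastest. The conditions
\beq
L\psi_n=S\psi_{n-1},\qquad \psi_n=o(\psi_0)\quad(z\to+\infty),\qquad n\geq1,
\label{eq:chain}
\eeq
have at most one solution, and $\sum\lambda^n\psi_n$ then solves \eqref{eq:panto}. Near $z=0$, $\psi_n$ is a sum of power series multiplied by $z^{-a_\beta+jg}$, $0\leq j\leq n$. Let $C^\alpha_n$ be the coefficient of $z^{-a_\alpha}$. The \emph{connection coefficients} of $L$ are $C^\alpha(\lambda)=\sum_n\lambda^nC^\alpha_n$.

\medskip
{\bf Theorem 3.} \emph{Fix $N$.}
\begin{enumerate}
\item \emph{For all but finitely many $\tau$, the pantograph opers of level $N$ index a basis of $V_N$ consisting of joint eigenvectors of $\bf H$ and all ${\bf A}^\alpha_n$. If $L$ corresponds to $Q=\prod(y-\xi_i)$ under Theorem 1, the eigenvalue of $\bf H$ is $\sum_i(2\xi_i-1+g)$.}
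\item \emph{For all but countably many $\tau$ the joint spectrum is simple. So the opers are in bijection with the eigenstates.}
\item \emph{For all but countably many $\tau\in(0,1)$, the problem \eqref{eq:chain} is solvable for each of these opers, and the eigenvalue of ${\bf A}^\alpha(\lambda)$ is the entire function $C^\alpha(\lambda)/C^\alpha(0)$.}
\end{enumerate}

The proof takes the rest of this section.

\subsection{Splitting a system of particles}

Consider two groups of variables, $x\in\BC^N$ and $y\in\BC^n$. Superscripts show on which group an operator acts, and $d_a=d_a^xd_a^y$. Put
\[
\Omega=\exp\Big(-g\sum_{k\geq1}\frac1k\,\ad p^x_k\,\ad p^y_{-k}\Big),\qquad \zeta(s)=\frac{(s+g)(s+1-g)}{s(s+1)} .
\]
Let $G$ be a diagonal operator with $G(x+1_j,y)/G(x,y)=\prod_i\zeta(x_j-y_i)$.

\medskip
{\bf Lemma 2.} \emph{There is a series $J=1+J_1+J_2+\dots$ of rational difference operators, where $J_l$ has degree $l$ in $x$, degree $-l$ in $y$, and only nonnegative shifts in $x$, such that}
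\begin{enumerate}
\item \emph{$\Omega(d_a)\,J=J\,d_a$ for all $a$;}
\item \emph{for $k>0$, $\ J^{-1}(p^x_k+p^y_k)J=Gp^x_kG^{-1}+(\text{terms of positive degree in }y)$.}
\end{enumerate}
\emph{The denominators of $J_l$ are products of linear functions with integer coefficients.}

\medskip
{\bf Proof.} Let $u$ and $w$ be the Jack variables of the groups $y$ and $x$. Expanded for $|w|\ll|u|$, the operator ${\sf H}(u,w)$ becomes
\[
\mathcal E=E^x+E^y-2g(g-1)\sum_{k\geq1}k\,p^x_kp^y_{-k}.
\]
The commutator with $E^x+E^y$ multiplies a nonzero shift by a nonzero linear function. So the equation $\mathcal EJ=J(E^x+E^y)$ determines $J$ recursively, and $J$ has the stated form.

On a suitable branch, $\CalK_{n+N}(u,w;v,w')$ is a constant times
\[
\CalK_n(u,v)\,\CalK_N(w,w')\prod_{i,j}\left(\frac{(1-w_j/u_i)(1-w'_j/v_i)}{(1-w_j/v_i)(1-w'_j/u_i)}\right)^g .
\]
Up to a constant, this is the kernel of $\Omega(d_0)$. By \eqref{eq:kernel}, $\Omega(d_0)$ commutes with $\mathcal E$. So does $\Omega(d_a)$, since translating all $x_j,y_i$ changes $\mathcal E$ by a linear function of the total degree. Therefore $J^{-1}\Omega(d_a)J$ commutes with $E^x+E^y$. It is thus diagonal, and equals its leading term $d_a$. This proves (1).

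For (2), take a partition $(\mu,\kappa)$ with $n+N$ parts and $\mu_n\gg\kappa_1$, and expand its Jack function for $|w|\ll|u|$. By the branching rule, the products ${\sf P}_{\mu'}(u){\sf P}_{\kappa'}(w)$ that occur have $\mu'\subset\mu$ and $\kappa'\supset\kappa$. The leading term is $c\,|x,y\rangle$, where $(y,x)$ is the label of $(\mu,\kappa)$ and
\[
c=\text{const}\prod_{i,j}\frac{\Gamma(y_i-x_j)}{\Gamma(y_i-x_j+g)} .
\]
The expansion is an eigenvector of $\mathcal E$. To any given order the eigenvalue is nonresonant once $\mu_n-\kappa_1$ is large, so the expansion equals $Jc\,|x,y\rangle$. These points are Zariski dense. Hence $J^{-1}e_k(u,w)J=c\,{\bf e}_kc^{-1}$, where ${\bf e}_k$ is the operator \eqref{eq:pieri} in $n+N$ variables. All its shifts are nonnegative. The terms with no shift in $y$ are those of $e^x_k$, multiplied for each $j\in I$ by
\[
\prod_i\frac{x_j-y_i+g}{x_j-y_i}\cdot\frac{y_i-x_j-1+g}{y_i-x_j-1}=\prod_i\zeta(x_j-y_i).
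\]
This gives (2) for the $e_k$, and hence for the $p_k$. $\blacksquare$

\subsection{Bethe covectors}

Operators with nonnegative shifts act on the span of the $|x+\nu\rangle$, $\nu\geq0$, modulo the vectors with some $\nu_i\geq2$. This quotient has the basis $|I\rangle=\pi_I(x)|x+1_I\rangle$, where $I\subset[N]=\{1,\dots,N\}$. In this basis $e_k=\sum_{|I|=k}b_I$, where
\[
b_I|I'\rangle=\prod_{i\in I,\,j\in I'}\zeta(x_j-x_i)\,|I\cup I'\rangle
\]
if $I\cap I'=\emptyset$, and $b_I|I'\rangle=0$ otherwise. The $b_I$ span an algebra $\CalB$, generated by the $b_{\{i\}}$. Conjugation by $d_a$ or $\tau^{\deg}$ rescales each $b_I$.

Let $Q$ be a Bethe polynomial, and specialize $x_i=\xi_i-1$. Put ${\bf d}=\tau^{\deg}d_{a_1}\cdots d_{a_r}$, normalize each diagonal factor to act as $1$ on $|\emptyset\rangle$, and let $\ell(X)=\langle[N]|X|\emptyset\rangle$. For $I=[N]\setminus\{i\}$,
\[
\frac{\ell(b_I\,{\bf d}\,b_{\{i\}})}{\ell(b_{\{i\}}\,b_I\,{\bf d})}=\tau\,\frac{P(\xi_i-\ve_3)}{P(\xi_i)}\prod_{j\neq i}\frac{\zeta(x_i-x_j)}{\zeta(x_j-x_i)}=-\fa(\xi_i)=1 .
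\]
So the Bethe equations say that $\ell$ is a trace:
\beq
\ell(bX)=\ell(Xb),\qquad b\in\CalB,\quad X\in\CalB{\bf d}.
\label{eq:trace}
\eeq
For $h=h_1(t^1)\cdots h_r(t^r)\in V_N$ define
\[
\Phi(h)=h_1(\ad p^x)(d^x_{a_1})\cdots h_r(\ad p^x)(d^x_{a_r}),\qquad \ell_Q(h)=\ell\big(\tau^{\deg}\Phi(h)\big).
\]
Finally put
\[
F(y)=\tau^y\,\frac{Q(y+1-g)Q(y+g)}{Q(y)Q(y+1)}\prod_\beta\gamma(y-a_\beta),
\]
\beq
X_n(y)=\sum_{\mu_1\geq\dots\geq\mu_n\geq0}\ \prod_{i=1}^nF\big(y+\mu_i+g(n-i)\big).
\label{eq:Xn}
\eeq
The $X_n$ are the coefficients of the ordered product $\prod_{m\geq0}\big(1-\lambda F(y+m)T^g\big)^{-1}$, a bosonic counterpart of one half of the product in \cite{GN}.

\medskip
{\bf Lemma 3.} \emph{The covector $\ell_Q$ is nonzero, and $\ell_Q{\bf H}=\sum_i(2\xi_i-1+g)\,\ell_Q$. If no $\xi_i$ lies in $\bigcup_\beta(a_\beta+\Lambda)$, then $\ell_Q{\bf A}^\alpha_n=X_n(a_\alpha)\,\ell_Q$.}

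\medskip
{\bf Proof.} Let $p^{(\beta)}_k$ denote the insertion of $p^x_k$ after the $\beta$-th factor of $\Phi(h)$, for $0\leq\beta\leq r$. Multiplying $h$ by $t^\beta_k$ inserts $p_k^{(\beta-1)}-p_k^{(\beta)}$. By \eqref{eq:trace}, under $\ell(\tau^{\deg}\,\cdot\,)$ we have $p_k^{(0)}=\tau^kp_k^{(r)}$. Hence
\beq
\begin{aligned}
&\sum_\alpha t^\alpha_k=(\tau^k-1)\,p_k^{(r)},\\
&p_k^{(\beta-1)}+p_k^{(\beta)}=\sum_\alpha\Big(\operatorname{sgn}(\alpha-\beta)-\frac{1+\tau^k}{1-\tau^k}\Big)t^\alpha_k .
\end{aligned}
\label{eq:insert}
\eeq
By the first formula, a suitable polynomial in the $\sum_\alpha t_k^\alpha$ is mapped to $\ell({\bf d}\,e_N)\neq0$. So $\ell_Q\neq0$.

\emph{The Hamiltonian.} Put $t_k=p_k(u)-p_k(v)$ and $s_k=p_k(u)+p_k(v)$. Direct differentiation gives
\[
\sum_i\big(u_i^{k+1}\partial_{u_i}+v_i^{k+1}\partial_{v_i}\big)\log\CalK_N=\frac g2\Big(\sum_{l=1}^{k-1}t_lt_{k-l}-ks_k-t_k\Big).
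\]
Apply ${\sf H}(u)-{\sf H}(v)$ to $h(t)\CalK_N$, use \eqref{eq:kernel}, and translate $x$ by $a$. We find that the commutator of $E$ with $h(\ad p)(d_a)$ is obtained by applying to $h$ the operator
\[
\sum_{k,l}\big(kl\,t_{k+l}\partial_k\partial_l+g(k+l)t_kt_l\partial_{k+l}\big)+(2a-g)\sum_kk\,t_k\partial_k+(1-g)\sum_kk^2s_k\partial_k .
\]
Here $s_k$ is the sum of left and right multiplication by $p_k$. Sum over the $r$ factors and use \eqref{eq:insert}:
\[
\ell\big(\tau^{\deg}[E,\Phi(h)]\big)=\ell_Q\big(({\bf H}-gN)h\big).
\]
The left side is $\sum_i(2x_i+1)\,\ell_Q(h)$, which gives the eigenvalue.

\emph{Specializing $J$.} For generic $x$ we have $\Omega(d_a)=(1+\sum_{l\geq1}\omega_l)d_a$, where the $\omega_l$ are difference operators in $y$ with coefficients in $\CalB$. Lemma 2(1) reads
\[
J_l-d_aJ_ld_a^{-1}=-\sum_{m=1}^l\omega_m\,d_aJ_{l-m}d_a^{-1}.
\]
On a term that shifts the $x_i$, $i\in I$, conjugation by $d_a$ multiplies by
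\[
\prod_{i\in I}\frac{x_i-a+g}{x_i-a+1}
\]
times a factor depending on $y$. On $\CalF^\alpha_n$ that factor has all its zeros and poles at $a\in a_\alpha+\Lambda$. The displayed product is nonconstant in $a$ and has none there. So for generic $a$ the multiplier is not $1$, and we can solve the recursion.

It follows that $J$ has coefficients in $\CalB$, is regular at our $x$ and at every point of $\CalF^\alpha_n$, and preserves $\CalF^\alpha_n$. Each linear factor of a reduced denominator then takes nonzero values in one coset of $\BZ$, so it is bounded away from zero. Thus $J$ and $J^{-1}$, which are finite sums on the quotient, have coefficients of polynomial growth in $\mu$.

\emph{The Baxter operators.} By the definitions,
\[
\ell_Q({\bf A}^\alpha_nh)=(\ell\otimes\Tr)\Big(\tau^{\deg^x+\deg^y}\prod_\beta h_\beta(\ad p^x+\ad p^y)\big(\Omega(d_{a_\beta})\big)\Big).
\]
By Lemma 2, the product over $\beta$ equals
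\[
J\Big(G\,\Phi(h)\,G^{-1}\prod_\beta d^y_{a_\beta}+\text{terms of positive degree in }y\Big)J^{-1}.
\]
The operator $J$ commutes with the total degree. By \eqref{eq:trace} and cyclicity of the absolutely convergent trace, $J$ and $J^{-1}$ cancel. The terms of positive degree in $y$ have zero trace. Conjugation by $G$ multiplies $\ell_Q(h)$ by
\[
\prod_{i,j}\zeta(x_j-y_i)=\prod_i\frac{Q(y_i+1-g)Q(y_i+g)}{Q(y_i)Q(y_i+1)} .
\]
Since $d^y_{a_\alpha}$ vanishes for $\mu_n<0$, the trace is $X_n(a_\alpha)\,\ell_Q(h)$. $\blacksquare$

\subsection{Completeness}

Each root \eqref{eq:roots} is a nonconstant function of $\tau$. So the last hypothesis of Lemma 3 holds outside a countable set.

We show that the $D_N$ branches have different eigenvalues. Let $Q_0$ be the limit of a branch at $\tau=0$, and write $a=a_1$. Suppose that a term of $X_n(a)$ has exactly $k$ parts $\mu_i=0$. These parts contribute the telescoping product
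\[
\frac{Q(a+kg)\,Q(a+1-g)}{Q(a)\,Q(a+1+(k-1)g)} .
\]
The other ratios of $Q$'s stay bounded as $\tau\to0$, because $Q_0(a+m+jg)\neq0$ for integers $m\geq1$. So the term $\mu=0$ dominates:
\[
\frac{Q(a)}{Q(a+1-g)}\cdot\frac{X_n(a)}{\prod_{j=0}^{n-1}\tau^{a+jg}\prod_\beta\gamma(a+jg-a_\beta)}\ \longrightarrow\ \frac{Q_0(a+ng)}{Q_0(a+ng+1-g)} .
\]
Taking ratios for different large $n$, we see that the eigenvalues determine the rational function $Q_0(y)/Q_0(y+1-g)$, which equals $1$ at infinity. This function determines $Q_0$, and hence the branch.

So for generic small $\tau$ the $D_N$ covectors $\ell_Q$ have distinct joint eigenvalues, and form a basis of $V_N^*$. They are algebraic in $\tau$, so they form a basis outside a finite set. By continuity they are eigencovectors of all ${\bf A}^\alpha_n$ there. By analytic continuation their eigenvalues are distinct outside a countable set. Together with Theorems 1 and 2, this proves parts (1) and (2) of Theorem 3.

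\subsection{Connection coefficients}

Let $0<\tau<1$, and assume that no root of $Q$ lies in $\bigcup_\beta(a_\beta+\Lambda)$. Separating the terms with $\mu_n=0$ in \eqref{eq:Xn} gives
\[
X_n(y)=X_n(y+1)+F(y)X_{n-1}(y+g).
\]
Equivalently, the functions
\[
\phi_n(y)=X_n(y)\,\frac{Q(y)}{q(y)}\prod_\beta\Gamma(y-a_\beta)
\]
satisfy $M\phi_0=0$ and $M\phi_n=S\phi_{n-1}$. They are holomorphic in a right half plane and decay exponentially in vertical directions. For large $\sigma$ put
\[
\psi_n=K\,\frac1{2\pi i}\int_{\operatorname{Re}y=\sigma}\phi_n(y)\,z^{-y}\,dy .
\]
Apply the identity $LKQ(\vt)=K'\mathcal M$ of Step 3 to the transform of $\phi_n/Q$. It gives $L\psi_0=0$ and $L\psi_n=S\psi_{n-1}$.

In the half plane, $|X_n(y)|$ is at most $\tau^{n\operatorname{Re}y}$ times a power of $|y|$. Take $\sigma=z^{1/r}$. By Stirling's formula, for some $b$ depending on $n$,
\[
\psi_n=O\big(z^b\,\tau^{nz^{1/r}}\exp(-rz^{1/r})\big),\qquad z\to+\infty .
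\]
We shall see in a moment that $\psi_0\neq0$. So $\psi_0$ is the fastest decaying solution, and \eqref{eq:chain} holds.

To expand at $z=0$, move the contour to the left. The operator $K$ is a power series in $z$ with constant term $Q(\vt-g)$. So only poles of $\phi_n$ in $a_\alpha+\BZ_{\geq0}$ can contribute to the coefficient of $z^{-a_\alpha}$. The only such pole is the simple pole of $\Gamma(y-a_\alpha)$ at $y=a_\alpha$. Hence
\[
C^\alpha_n=X_n(a_\alpha)\,\frac{Q(a_\alpha)}{Q(a_\alpha+1-g)}\prod_{\beta\neq\alpha}\Gamma(a_\alpha-a_\beta).
\]
Thus $C^\alpha_0\neq0$ and $C^\alpha_n/C^\alpha_0=X_n(a_\alpha)$. By Lemma 3 this is the eigenvalue of ${\bf A}^\alpha_n$.

Finally, $|F(a_\alpha+s)|\leq\text{const}\cdot\tau^{s/2}$ for $s\in\BZ_{\geq0}+g\BZ_{\geq0}$. So $|X_n(a_\alpha)|\leq\text{const}^n\,\tau^{gn(n-1)/4}$, and $C^\alpha(\lambda)$ is entire. This completes the proof of Theorem 3. $\blacksquare$

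\section{Interpretation in gauge theory}

The space $V_N$ is the localized equivariant cohomology of the moduli space of framed $U(r)$ instantons of charge $N$. The rotation weights are $\ve_1,\ve_2$, and the $a_\alpha$ are the framing weights. After a change of normalization and the addition of a scalar, \eqref{eq:ILW} is quantum multiplication by the divisor class. For generic parameters this operator generates the quantum cohomology ring \cite{OP}, \cite[Ch.~14]{MO}.

Theorems 2 and 3 therefore give a presentation of that ring for generic parameters. The generators are the coefficients of $Q$, and the relations say that the truncated $q$-characters \eqref{eq:chi} have no poles. These are Dyson--Schwinger equations in the sense of \cite{N}. At $\tau=0$ they reduce to \eqref{eq:classical}, where $Q$ is the Chern polynomial of the tautological bundle. Theorem 1 says that the points of the spectrum of the ring, which are the vacua of the two dimensional ADHM gauge theory, are the pantograph opers.

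For $r=1$ the moduli space is the Hilbert scheme of $N$ points in the plane. Take $a_1=0$. The oper is determined by $W$, and $\psi_0=e^{-z}W(z/\tau)/W(z)$. Suppose the roots $z_k$ of $W$ are simple and no two have ratio $\tau$. Then the absence of logarithms in $\psi_1$ is the system
\[
(1-\tau)z_k=g+\sum_{j\neq k}\Big(\frac{z_k}{z_k-\tau z_j}+\frac{\tau z_k}{\tau z_k-z_j}-\frac{2z_k}{z_k-z_j}\Big).
\]
For $N=1$ we get $z_1=g/(1-\tau)$, and the connection coefficient $C_1/C_0$ is an elementary integral:
\[
\int_0^\infty w^{g-1}e^{-(1-\tau)w}\,\frac{(w/\tau-z_1)(\tau w-z_1)}{(w-z_1)^2}\,dw=\frac{\Gamma(g)}{(1-\tau)^g}\Big(1+g\,\frac{(1-\tau)^2}{\tau}\Big),
\]
where the contour avoids $z_1$. Computing the trace ${\bf A}_1$ directly on $V_1$ gives the same value.

For $r=2$, compare the terms of order $z^0$ at $z=\infty$ in \eqref{eq:dress}, and take the subleading behaviour in $\vt$. The eigenvalue of $\bf H$ comes out linear in the positions of the apparent singularities:
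\[
\sum_i(2\xi_i-1+g)=N(a_1+a_2)+\frac{1-\tau}{g}\sum_kz_k .
\]
If we formally put $\tau=1$, the dilation disappears. The substitution $z\propto w^{2/g}$ then turns \eqref{eq:panto} into a Schr\"odinger equation of the type considered in \cite{BLZ}.

We have not treated $\tau=1$, rational $g$, resonant $a_\alpha$, or the exceptional twists in Theorems 2 and 3. Nor do we address the Taub--NUT interpretation conjectured in \cite{GN}. We expect the finite Jacobi identity to play the same role for general circular quivers and in $K$-theory.

\end{document}
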